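\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{Theorem}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\ba}{\mathbf a}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Uniqueness of slowly rotating Myers--Perry black holes]{Uniqueness of slowly rotating Myers--Perry black holes in all dimensions}
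\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every spacetime dimension at least five, we prove that a smooth, stationary, asymptotically flat vacuum black hole near the Schwarzschild solution is a Myers--Perry black hole. Neither analyticity nor axial symmetry is assumed. The same conclusion follows for black holes of any topology that have bounded geometry and a thin ergoregion.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a connected $n$-dimensional manifold with nonempty compact boundary and one Euclidean end. A tensor on $\R\times\Sigma$ is called \emph{stationary} if it is invariant under $T=\pa_t$. By a \emph{stationary vacuum black hole} we mean a stationary, asymptotically flat Lorentzian metric $g$ on $\R\times \Sigma$, smooth up to the boundary, such that
\begin{equation}\label{eq:bh}
\Ric_g=0\quad\mbox{ and }\quad \R\times\pa\Sigma\ \mbox{ is a null hypersurface}.
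\end{equation}
The boundary is the horizon. The set where $T$ is spacelike is the \emph{ergoregion}, and the stationary equations are not elliptic there.

The uniqueness problem asks which solutions of \eqref{eq:bh} exist. For $n=3$ the classical theorems single out the Kerr family, assuming analyticity or axial symmetry; see \cite{CCH}. Alexakis, Ionescu, and Klainerman removed these assumptions near Kerr \cite{AIK1} and for slowly rotating black holes of bounded geometry \cite{AIK2}. For recent work on the general case, see \cite{HKWX,HLLZ}. Hintz \cite{Hintz} deduced local uniqueness of slowly rotating black holes with positive cosmological constant from their nonlinear stability. All these results concern four spacetime dimensions.

For $n\ge4$ the counterpart of the Kerr family was found by Myers and Perry \cite{MP}, and uniqueness fails in general. There are black rings \cite{ER1}, and numerically one finds new branches bifurcating from rapidly rotating Myers--Perry solutions \cite{DSW}. Static black holes are still unique \cite{Hwang,GIS}. This leads to the question of whether uniqueness survives for slow rotation; see \cite{Kodama} and the survey \cite{ER2}. Kodama \cite{Kodama} gave a positive answer for the linearized equations. For the nonlinear equations, uniqueness theorems are available when $n=4$ and there are two commuting rotational symmetries \cite{MI,HY}. However, the rigidity theorems of \cite{HIW,MoI} provide only one such symmetry, and Reall \cite{Reall} conjectured that some black holes have no more than that. To our knowledge, no uniqueness theorem for rotating asymptotically flat vacuum black holes was known for $n\ge5$, nor for $n=4$ without additional symmetry. The purpose of this paper is to prove such a theorem for all $n\ge 4$.

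We recall the explicit solutions. Let $\eta=-dt^2+|dx|^2$ on $\R\times\R^n$, and write $r=|x|$ and $\theta=x/r$. Let $\gamma$ be the round metric on $\bS^{n-1}$. For a skew-symmetric $n\times n$ matrix $\ba$, define spheroidal coordinates $\rho>0$, $\omega\in\bS^{n-1}$ and their Jacobian $J$ by
\[
x=(\rho+\ba)\omega,\qquad dx=J\,d\rho\,d\omega .
\]
The Myers--Perry metric with mass parameter $\mu>0$ is
\begin{equation}\label{eq:MP}
g_{\mu,\ba}=\eta+\frac{\mu\rho}{J}\,(dt+\omega\cdot dx)^2 .
\end{equation}
When $\ba$ is in block diagonal form, this is the Kerr--Schild expression given in \cite{MP}. We only use small $\ba$. The horizon is then $\{\rho=\rho_+\}$, where $\rho_+$ is the largest root of $\det(\rho+\ba)=\mu\rho^2$, and we call $\R\times\{\rho\ge\rho_+\}$ the \emph{Myers--Perry exterior}. For $(\mu,\ba)=(1,0)$ we obtain the Schwarzschild metric
\[
g_0=-f\,dv^2+2\,dv\,dr+r^2\gamma,\qquad f=1-r^{2-n},\quad v=t+r,
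\]
on $\R\times M$, where $M=\{x\in\R^n:r\ge1\}$.

\begin{Theorem}\label{th:local}
Let $n\ge4$ and $q\in(1,2)$. There exist an integer $m$ and $\epsilon>0$ with the following property. If $g$ is a stationary vacuum black hole on $\R\times M$ and $\|g-g_0\|_{C^m_{-q}}<\epsilon$, then $(\R\times M,g)$ is isometric to a Myers--Perry exterior with $(\mu,\ba)$ near $(1,0)$. The isometry commutes with time translations.
\end{Theorem}

The weighted spaces are defined in Section~\ref{se:structure}. We do not assume that the horizon is a Killing horizon or that it has a bifurcation surface. It is part of the conclusion that $g$ is analytic and has $\lfloor n/2\rfloor$ commuting rotational symmetries. In particular, the black holes conjectured by Reall do not occur near Schwarzschild.

Closeness to $g_0$ can be replaced by a priori bounds and slow rotation, in the spirit of \cite{AIK2}. On a general $\Sigma$, fix a Riemannian metric $e$ that is Euclidean on the end, and use $\eta=-dt^2+e$ and $e$ to define the norms. Fix also a defining function $z\ge0$ of $\pa\Sigma$ that equals $1$ outside a compact set.

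\begin{Theorem}\label{th:slow}
Let $n\ge4$ and $q>\frac{n-2}2$, and let $\Lambda_0,\Lambda_1,\dots$ be positive constants. There exists $\epsilon>0$ with the following property. Let $g$ be a stationary vacuum black hole on $\R\times\Sigma$ with $|g^{-1}|\le\Lambda_0$ and $\|g-\eta\|_{C^j_{-q}}\le\Lambda_j$ for all $j$. If
\[
g(T,T)\le\epsilon-z/\Lambda_0\quad\mbox{ on }\Sigma,
\]
then $(\R\times\Sigma,g)$ is isometric to a Myers--Perry exterior.
\end{Theorem}

The last hypothesis confines the ergoregion to a thin layer around the horizon. Nothing is assumed about the topology of the horizon or the number of its components. In both theorems $\epsilon$ is obtained by compactness and is not explicit.

To explain the proof, we linearize \eqref{eq:MP} at $(1,0)$ in the direction $(\dot\mu,\dot\ba)$. Since $\rho=r+O(|\ba|^2)$ and $J=r^{n-1}+O(|\ba|^2)$, the result is
\[
\dot g_{\dot\mu,\dot\ba}=r^{2-n}\big(\dot\mu\,dv^2-2\,dv\,\langle\dot\ba\theta,d\theta\rangle\big).
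\]
We need to know that, up to gauge, these are the only stationary deformations.

\begin{Theorem}\label{th:linear}
Let $n\ge4$ and $q\in(1,2)$. Let $h\in C^{10}_{-q}$ be a stationary symmetric $(0,2)$-tensor on $\R\times M$ solving the linearized equation $\Ric'_{g_0}(h)=0$. Then
\[
h=\dot g_{\dot\mu,\dot\ba}+\cL_Xg_0
\]
for some $(\dot\mu,\dot\ba)$ and a stationary vector field $X$. The field $X$ is $C^2$ up to the horizon, and $X=\zeta^i\pa_i+O(r^{1-q})$ for a constant vector $\zeta\in\R^n$.
\end{Theorem}

For individual modes this conclusion goes back to Kodama \cite{Kodama}, who used master equations. We give a direct proof, assuming regularity only at the future horizon. It rests on the method that Alexakis, An, Ellithy, and Huang \cite{AAEH} introduced for Bartnik's static extension problem (see also \cite{Ellithy}). They change the spatial metric conformally, put the deformation in a geodesic gauge on the whole exterior, and apply an ODE comparison to the linearized structure equations of the spheres. In our setting the gauge must start at the horizon, where the conformal metric is singular. Moreover, the Riccati equation has a first integral only in their case $n=3$. We replace that integral by the observation that the Riccati and Laplace equations together form a system with nonnegative coefficients. This is carried out in Sections~\ref{se:structure} and~\ref{se:vanish}.

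Because of the ergoregion, the implicit function theorem does not take us from Theorem~\ref{th:linear} to Theorem~\ref{th:local}. In Section~\ref{se:estimate} we prove an estimate that loses one derivative relative to elliptic theory but is uniform near $g_0$. It is a stationary form of the red-shift estimate of Dafermos and Rodnianski \cite{DR}; compare the radial point estimates of Vasy \cite{Vasy}. We use it to construct harmonic coordinates. In Section~\ref{se:unique} we use it again to show that a sequence of counterexamples would produce a deformation excluded by Theorem~\ref{th:linear}.

\section{Stationary deformations and structure equations}\label{se:structure}

We write $u\in C^j_\delta$ if $u$ is $C^j$ up to the boundary and $|\pa^\alpha u|\le Cr^{\delta-|\alpha|}$ for $|\alpha|\le j$. The norm is the best constant $C$. For stationary tensors this refers to the components in the coordinates $(t,x)$. The indices $A,B$ refer to $\bS^{n-1}$. A prime denotes the radial derivative, except on $\Ric$, where it denotes linearization.

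In this section and the next, $h$ is as in Theorem~\ref{th:linear}. We call a quantity \emph{regular} if it is $C^6$ up to $r=1$. We will use the following observation several times.

\begin{lemma}\label{le:mono}
Let $Z(r)$ be a family of tensor fields on $\bS^{n-1}$ and let $p(r)>0$ for $r>1$. Suppose that $\langle (pZ')',Z\rangle_{L^2}\ge0$, that $p\langle Z',Z\rangle_{L^2}\to0$ as $r\to1$, and that $\|Z\|_{L^2}\to0$ as $r\to\infty$. Then $Z=0$.
\end{lemma}
\begin{proof}
The function $p\langle Z',Z\rangle_{L^2}$ is nondecreasing, hence nonnegative. Thus $\|Z\|_{L^2}$ is nondecreasing.
\end{proof}

\subsection{Rotation and the conditions at the horizon}
On $r>1$, define the static time $\bar t$ by $d\bar t=dv-dr/f$. Then $g_0=-f\,d\bar t^2+\g_0$ with $\g_0=f^{-1}dr^2+r^2\gamma$. Decompose
\[
h=-2f\tilde u\,d\bar t^2+2f\,\vartheta\,d\bar t+\h .
\]
In terms of the components of $h$ in the coordinates $(v,r,\theta)$,
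\begin{equation}\label{eq:split}
\begin{gathered}
\tilde u=-\frac{h_{vv}}{2f},\qquad \vartheta=\Big(\frac{h_{vv}}{f^2}+\frac{h_{vr}}f\Big)dr+\frac{h_{vA}}f\,d\theta^A,\\
\h_{rr}=\frac{h_{vv}}{f^2}+\frac{2h_{vr}}f+h_{rr},\qquad \h_{rA}=\frac{h_{vA}}f+h_{rA},\qquad \h_{AB}=h_{AB}.
\end{gathered}
\end{equation}
For a metric $-N^2(d\bar t-\vartheta)^2+\g$, the vacuum equations consist of
\begin{equation}\label{eq:twist}
\Div_\g(N^3d\vartheta)=0
\end{equation}
and the static vacuum equations for $(\g,N)$ with source terms quadratic in $d\vartheta$. The linearized equations therefore decouple. The form $\vartheta$ in \eqref{eq:split} solves \eqref{eq:twist} with $(\g,N)=(\g_0,\sqrt f)$. The pair $(\h,\tilde u)$ is a linearized static vacuum deformation of $(\g,\ln N)$.

\begin{lemma}\label{le:horizon}
After subtracting from $h$ a tensor $\dot g_{\dot\mu,\dot\ba}$ and a Lie derivative of $g_0$ supported in a bounded range of $r$, the following hold. The form $\vartheta$ is exact on $r>1$. The quantities $\tilde u$, $f\h_{rr}$, $\h_{rA}$, $\h_{AB}$ are $C^8$ up to $r=1$, and
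\begin{equation}\label{eq:nocone}
f\h_{rr}=2\tilde u\quad\mbox{ at }r=1.
\end{equation}
\end{lemma}
\begin{proof}
Write $h_{vA}=\pa_A\alpha+\beta_A$, where on each sphere $\alpha$ has mean zero and $\beta$ is co-closed. The radial component of \eqref{eq:twist} says that $\Delta_\gamma\big(\vartheta_r-(\alpha/f)'\big)=0$. Hence $\vartheta-\beta/f$ is exact, and there is a function $b(r)$ such that
\begin{equation}\label{eq:zeroth}
h_{vv}+fh_{vr}-f\alpha'+f'\alpha=b(r).
\end{equation}
The tangential component of \eqref{eq:twist} is $\big(r^{n-3}f^2(\beta/f)'\big)'=r^{n-5}\,d^*d\beta$, where $d^*d$ acts on the unit sphere. For $Z=r^{-2}\beta$ this becomes
\[
(r^{n+1}Z')'=\frac{r^{n-1}}f\big(d^*d-2(n-2)\big)Z .
\]
The eigenvalues of $d^*d$ on co-closed $1$-forms are $(\ell+1)(\ell+n-3)$ for $\ell\ge1$. The lowest one is $2(n-2)$ and belongs to the Killing forms.

The left side of the equation is bounded at $r=1$, so the part of $Z$ orthogonal to the Killing forms vanishes there. It then vanishes identically by Lemma~\ref{le:mono}. The Killing part decays, so it equals $r^{-n}$ times a fixed Killing form. Subtracting a suitable $\dot g_{0,\dot\ba}$, we obtain $\beta=0$.

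Next add $\cL_Xg_0$ with $X=\chi(r)\,h_{vv}(1,\theta)\,\pa_r/f'(1)$ in the coordinates $(v,r,\theta)$, where $\chi$ is a cutoff equal to $1$ near $r=1$. This preserves $\beta=0$ and achieves $h_{vv}=0$ at $r=1$. Now \eqref{eq:zeroth} gives $\alpha=0$ at $r=1$. Its derivative shows that
\[
h_{vv}'+f'h_{vr}=b'(1)\quad\mbox{ at }r=1,
\]
which is a constant. The same change of gauge turns $\dot g_{1,0}$ into $(r^{2-n}-r^{1-n})dv^2$ near $r=1$, and for this tensor the constant is $1$. Subtracting a multiple of it, we arrive at a $C^9$ tensor with
\[
h_{vv}=0,\qquad h_{vA}=0,\qquad h_{vv}'+f'h_{vr}=0\qquad\mbox{ at }r=1 .
\]
The remaining claims follow from \eqref{eq:split}. Both sides of \eqref{eq:nocone} equal $h_{vr}$.
\end{proof}

From now on $h$ is normalized as in Lemma~\ref{le:horizon}. Since $\cL_{\phi T}g_0=-2f\,d\phi\,d\bar t$ for a function $\phi$ on $\{r>1\}$, the term containing $\vartheta$ is pure gauge. It remains to study $(\h,\tilde u)$.

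\subsection{Conformal change and a geodesic gauge from the horizon}
Let $c=\frac{n-1}{n-2}$. For $\hat g=N^{2/(n-2)}\g$ and $u=\ln N$, the static vacuum equations are
\begin{equation}\label{eq:conformal}
\Ric_{\hat g}=c\,du\otimes du,\qquad \Delta_{\hat g}u=0 .
\end{equation}
The Schwarzschild solution becomes
\[
\hat g_0=\psi^2dr^2+R^2\gamma,\qquad u_0=\tfrac12\ln f,\qquad\mbox{where }\psi=f^{c/2-1},\quad R^2=r^2f^{c-1}.
\]
The deformation becomes $(\tilde g,\tilde u)$ with $\tilde g=f^{c-1}\big(\h+\frac2{n-2}\tilde u\,\g_0\big)$.

\begin{proposition}\label{pr:gauge}
There is a vector field $X$ on $\{r>1\}$ such that, after adding $(\cL_X\hat g_0,X(u_0))$ to $(\tilde g,\tilde u)$, we have $\tilde g=R^2k$ for a family $k(r)$ of symmetric tensors on $\bS^{n-1}$. Moreover:
\begin{enumerate}
\item $k$ and $\tilde u$ are regular, and $\tilde u=0$ at $r=1$;
\item $\tilde u$ and the transverse traceless part of $k$ tend to zero as $r\to\infty$.
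\end{enumerate}
\end{proposition}
\begin{proof}
We have $\tilde g_{rr}=\psi^2\sigma$ with $\sigma=f\h_{rr}+\frac2{n-2}\tilde u$. By \eqref{eq:nocone}, $\sigma=2c\tilde u$ at $r=1$. For $X=\xi\pa_r+X^A\pa_A$,
\[
(\cL_X\hat g_0)_{rr}=2\psi(\psi\xi)',\qquad (\cL_X\hat g_0)_{rA}=\psi^2\pa_A\xi+R^2\gamma_{AB}(X^B)' .
\]
Since $\psi^2/R^2=1/(r^2f)$, the radial components of $\tilde g$ are cancelled by
\[
\xi=-\frac1{2\psi}\int_1^r\psi\sigma,\qquad X^B=-\gamma^{AB}\int_1^r\frac1{r^2}\Big(\h_{rA}+\frac{\pa_A\xi}f\Big).
\]
The function $\psi$ is $(r-1)^{c/2-1}$ times a smooth positive function. Rescaling the interval of integration to $[0,1]$ shows that $\xi/(r-1)$ is $C^8$ up to $r=1$. Its value there is $-\sigma/c=-2\tilde u$. Therefore the new function $\tilde u+\xi f'/(2f)$ is regular and vanishes at $r=1$.

The new tangential part is $R^2k$ with
\[
k=r^{-2}h_{AB}\,d\theta^Ad\theta^B+\Big(\frac{2\tilde u}{n-2}+\frac{2\xi R'}R\Big)\gamma+\cL_{X^A\pa_A}\gamma,
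\]
where $\tilde u$ is the old function. This tensor is regular, and only its first term contributes to the transverse traceless part. Finally, $\xi$ is bounded because $q>1$, so $X(u_0)\to0$ at infinity.
\end{proof}

Define
\[
w=-\tfrac12(\tr_\gamma k)'\qquad\mbox{ and }\qquad \cE(k)=\Ric'_\gamma(k)-(n-2)k .
\]

\begin{proposition}\label{pr:structure}
In the gauge of Proposition~\ref{pr:gauge},
\begin{align}
(r^2f^{c/2}w)'&=c\,r^2f^{c/2-1}f'\,\tilde u',\label{eq:S1}\\
(r^{n-1}f\tilde u')'&=-r^{n-3}\Delta_\gamma\tilde u+\tfrac{n-2}2\,w.\label{eq:S2}
\end{align}
If $\tilde u$ and $w$ vanish identically, then $k'$ is transverse traceless and
\begin{equation}\label{eq:S3}
(r^{n-1}fk')'=2r^{n-3}\cE(k).
\end{equation}
\end{proposition}
\begin{proof}
The unit normal $\nu=\psi^{-1}\pa_r$ of the spheres is unchanged by the deformation. Let $S$ be the shape operator of the spheres, $H=\tr S$, and $\hat\gamma$ the induced metric. In a geodesic gauge,
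\begin{align*}
\Ric(\nu,\nu)&=-\nu H-\tr S^2, & \Ric(\nu,\cdot)^\intercal&=\Div S-dH,\\
\Ric^A{}_B&=(\Ric_{\hat\gamma})^A{}_B-\nu(S^A{}_B)-HS^A{}_B, & \Delta u&=\nu\nu u+H\nu u+\Delta_{\hat\gamma}u .
\end{align*}
On the background, $S=(\nu R/R)\,\mathrm{Id}$, and $H_0=(n-1)\nu R/R$. The deformations of $S$ and $H$ are $\frac12\gamma^{-1}\nu k$ and $\tilde H=-w/\psi$. Linearizing the first and last identities and using \eqref{eq:conformal}, we find
\[
\nu(R^2\tilde H)=-2cR^2\,\nu u_0\,\nu\tilde u,\qquad
\nu\nu\tilde u+H_0\nu\tilde u+R^{-2}\Delta_\gamma\tilde u+\tilde H\,\nu u_0=0 .
\]
These are \eqref{eq:S1} and \eqref{eq:S2}, because
\[
R^2/\psi=r^2f^{c/2},\qquad R^{n-1}/\psi=r^{n-1}f,\qquad R^{n-3}\psi=r^{n-3},\qquad r^{n-1}fu_0'=\tfrac{n-2}2 .
\]

Suppose that $\tilde u=w=0$. Then $\tr_\gamma k'=0$ and $\Ric'_{\hat g_0}(\tilde g)=0$. The Codazzi identity gives $\Div_\gamma k'=0$. The tangential Ricci curvature of $\hat g_0$ is zero, so the third identity gives $\nu\nu k+H_0\nu k=2R^{-2}\cE(k)$. This is \eqref{eq:S3}.
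\end{proof}

\section{Vanishing of the lapse deformation}\label{se:vanish}

In this section we prove Theorem~\ref{th:linear}. The main step is to show that $\tilde u=0$. Let $U(r)$ and $W(r)$ be the coefficients of $\tilde u$ and $w$ along a spherical harmonic with eigenvalue $\lambda\ge0$ of $-\Delta_\gamma$. Then $U(1)=0$. Integrating \eqref{eq:S1} and \eqref{eq:S2} from the horizon gives
\begin{equation}\label{eq:ode}
r^2f^{c/2}W=\int_1^rc\,r^2f^{c/2-1}f'\,U',\qquad
r^{n-1}fU'=\int_1^r\Big(\lambda r^{n-3}U+\tfrac{n-2}2W\Big).
\end{equation}

\begin{lemma}\label{le:ode}
Let $U\in C^2[1,\infty)$ and $W\in C^1[1,\infty)$ solve \eqref{eq:ode} with $U(1)=0$.
\begin{enumerate}
\item If $U'(1)>0$, then $U'>0$ on $[1,\infty)$.
\item If $U'(1)=0$, then $U=W=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $U'>0$ on $[1,r_1)$. Then $U>0$ on $(1,r_1]$, and $W>0$ there by the first equation. The second equation gives $U'(r_1)>0$. This proves the first item.

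For the second item, let $Q$ be the supremum of $|U'|/(r-1)$ on $(1,1+\varepsilon]$, which is finite. On this interval $f=(n-2)(r-1)(1+O(\varepsilon))$. The two equations give in turn
\[
|W|\le\Big(\frac{2c}{c+2}+O(\varepsilon)\Big)Q\,(r-1),\qquad
|U'|\le\Big(\frac{c}{2(c+2)}+O(\varepsilon)\Big)Q\,(r-1).
\]
Hence $Q=0$ when $\varepsilon$ is small. The differentiated system is nonsingular on $r>1$, so $U$ and $W$ vanish everywhere.
\end{proof}

\begin{proposition}\label{pr:vanish}
In the gauge of Proposition~\ref{pr:gauge}, we have $\tilde u=0$ and $k=\cL_V\gamma$ for a vector field $V$ on $\bS^{n-1}$ that does not depend on $r$.
\end{proposition}
\begin{proof}
Each coefficient $U$ vanishes at $r=1$ and at infinity, so it is not strictly monotone. Lemma~\ref{le:ode}, applied to $\pm(U,W)$, shows that $\tilde u=w=0$. By Proposition~\ref{pr:structure}, $k'$ is transverse traceless. The standard decomposition of symmetric tensors on the sphere therefore gives
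\[
k=Z(r)+\cL_V\gamma+\phi\gamma,
\]
where $Z$ is transverse traceless and $V,\phi$ do not depend on $r$. The variation formulas for the Ricci tensor \cite[Chapter 1.K]{Besse} give
\[
\cE(\cL_V\gamma)=0,\qquad \cE(Z)=\tfrac12(\nabla^*\nabla+2)Z,\qquad \tr_\gamma\cE(\phi\gamma)=-(n-2)\big(\Delta_\gamma\phi+(n-1)\phi\big).
\]
The trace of \eqref{eq:S3} shows that $\Delta_\gamma\phi=-(n-1)\phi$. Thus $\phi\gamma=-\frac12\cL_{\nabla\phi}\gamma$, and we absorb this term into $V$. What remains of \eqref{eq:S3} is
\[
(r^{n-1}fZ')'=r^{n-3}(\nabla^*\nabla+2)Z .
\]
Since $Z$ is regular and decays, it vanishes by Lemma~\ref{le:mono}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
Proposition~\ref{pr:vanish} says that $(\tilde g,\tilde u)=(\cL_V\hat g_0,V(u_0))$. Undoing the conformal change and the normalizations, we obtain $h-\dot g_{\dot\mu,\dot\ba}=\cL_Xg_0$ on $r>1$ for a stationary field $X$.

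Every vector field satisfies an identity of the form $\nabla^2X=\mathrm{Rm}*X+\nabla(\cL_Xg_0)$, where the terms on the right are contracted in a universal way. Along the rays, this is a linear system of ODEs for $(X,\nabla X)$. In the coordinates $(t,x)$ its coefficients and source are regular up to $r=1$. Hence $X$ is $C^2$ up to the horizon.

For large $r$ the identity gives
\[
|\pa^2X|\le C\big(r^{1-n}|\pa X|+r^{-n}|X|+r^{-1-q}\big).
\]
By Gronwall's inequality $\pa X$ is bounded, and then $\pa^2X=O(r^{-1-q})$. Therefore $X^\alpha=L^\alpha_ix^i+\zeta^\alpha+O(r^{1-q})$ with constant coefficients. Since $\cL_Xg_0$ decays, $L^0_i=0$ and $(L^j_i)$ is skew-symmetric. Rotations and $T$ are Killing fields of $g_0$, and subtracting them gives the stated form of $X$.
\end{proof}

\section{Estimates at the horizon and harmonic coordinates}\label{se:estimate}

On stationary functions, the wave operator of $g_0$ is
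\[
P_0=r^{1-n}\pa_r\big(r^{n-1}f\pa_r\big)+r^{-2}\Delta_\gamma .
\]
We write $\Omega^\beta$ for a product of $|\beta|$ rotation fields $x^i\pa_j-x^j\pa_i$. The weighted Sobolev space $H^s_\delta$ on $M$ has the norm
\[
\|u\|_{s,\delta}^2=\sum_{j+|\beta|\le s}\int_Mr^{-2\delta-n}\,|(r\pa_r)^j\Omega^\beta u|^2\,dx .
\]
We have $H^s_\delta\subset C^{s-n}_\delta$. For $\delta<\delta'$ we have $C^s_\delta\subset H^s_{\delta'}$, and the inclusion $H^{s+1}_\delta\subset H^s_{\delta'}$ is compact; see \cite{Bartnik}.

An \emph{$\epsilon$-perturbation of regularity $s$} is a scalar operator
\[
\cR=r^{-2}\sum_{j\le1,\ j+|\beta|\le2}e_{j\beta}\,(r\pa_r)^j\Omega^\beta\qquad\mbox{ with }\|e_{j\beta}\|_{C^s_0}\le\epsilon .
\]
It contains no second radial derivative. Suppose that $g$ is stationary and close to $g_0$, and that the boundary is null. Then $g^{rr}=g^{-1}(dr,dr)$ vanishes at $r=1$, so $g^{rr}/f$ is smooth and close to $1$. On stationary functions we therefore have
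\begin{equation}\label{eq:Pg}
\frac f{g^{rr}}\,\Box_g=P_0+\cR,
\end{equation}
where $\cR$ is an $\epsilon$-perturbation of regularity $m-1$ with $\epsilon\le C\|g-g_0\|_{C^m_{-q}}$. In general $P_0+\cR$ is not elliptic near $r=1$, because of the mixed derivatives.

\subsection{A uniform estimate}
Let $\Pi_L$ be the projection onto spherical harmonics of degree at most $L$, and let $\Pi_\infty$ be the identity. These operators commute with $\pa_r$ and with rotations, so they have norm $1$ on each $H^s_\delta$. For given $s$ and $\delta$, define
\[
\cX_\infty=H^{s+2}_\delta,\qquad \cX_L=\{u\in H^{s+1}_\delta:\ \Pi_Lu=u,\ P_0u\in H^s_{\delta-2}\}\quad\mbox{for }L<\infty .
\]
The functions may be vector valued.

\begin{proposition}\label{pr:estimate}
Let $\delta\in(2-n,0)$ and $K,K_1\ge0$, and let $s\ge K+2$ be an integer. There exist $\epsilon,C>0$ such that the following holds for all $L\le\infty$. Let $\cR$ be an $\epsilon$-perturbation of regularity $s$. Let $\cA=a^i\pa_i+a$ have matrix coefficients with
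\[
|\theta_ia^i|\le K,\qquad \sum_i\|a^i\|_{C^s_{-2}}+\|a\|_{C^s_{-3}}\le K_1 .
\]
Then $\cP=P_0+\Pi_L\cR+\cA$ satisfies
\begin{equation}\label{eq:estimate}
\|u\|_{s+1,\delta}\le C\big(\|\cP u\|_{s,\delta-2}+\|u\|_{0,0}\big)\qquad\mbox{ for all }u\in\cX_L .
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1: near the horizon.} Suppose first that $u$ is supported in $1\le r\le1+\varepsilon$, where $\varepsilon$ is so small that $f'\ge1$ there. In this step, $\|\cdot\|_j$ denotes the unweighted $H^j$ norm for the product measure. The constants $C$ do not depend on $\varepsilon$, $\epsilon$, or $L$. Let
\[
u_s=\pa_r^su,\qquad u_{s+1}=\pa_r^{s+1}u,\qquad \mathcal N=\sum_{|\beta|=1}\|\Omega^\beta u\|_s .
\]
We pair $\pa_r^s\cP u$ with $u_{s+1}$ in $L^2$. The projection $\Pi_L$ drops out because $\Pi_Lu_{s+1}=u_{s+1}$. The terms of order $s+2$, and the purely radial terms of order $s+1$, are as follows.

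The radial part of $P_0$ contributes
\[
\int\Big\langle fu_{s+1}'+\big((s+1)f'+\tfrac{n-1}rf\big)u_{s+1},\,u_{s+1}\Big\rangle\ge s\,\|u_{s+1}\|_0^2 .
\]
Here we integrated the first term by parts, and there is no boundary term since $f(1)=0$. When $L<\infty$ we only know that $u_{s+1}$ and $fu_{s+1}'$ lie in $L^2$. This suffices, because $f\int_{\bS^{n-1}}|u_{s+1}|^2\to0$ along a sequence $r\to1$.

The tangential second order part of $P_0+\cR$ is $\kappa^{AB}\nabla_A\nabla_B$ with $\kappa^{AB}$ symmetric and positive definite. We integrate by parts on the spheres and then in $r$. This gives
\[
\int\big\langle\kappa^{AB}\nabla_A\nabla_Bu_s,\,u_s'\big\rangle\ge\frac12\int_{r=1}\kappa^{AB}\langle\nabla_Au_s,\nabla_Bu_s\rangle-C\mathcal N\big(\mathcal N+\|u_{s+1}\|_0\big),
\]
and the boundary term is nonnegative.

The mixed terms of $\cR$ contribute $\int e\,\langle\Omega u_{s+1},u_{s+1}\rangle$. This is $O(\epsilon)\|u_{s+1}\|_0^2$ after integration by parts on the spheres. The radial first order terms of $\cR$ and $\cA$ contribute at least $-(K+C\epsilon)\|u_{s+1}\|_0^2$.

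Every other term of $\pa_r^s\cP u$ has order at most $s$, or has order $s+1$ and contains a tangential derivative. Its $L^2$ norm is at most $C(\mathcal N+\|u\|_s)$. Since $s\ge K+2$, we conclude for small $\epsilon$ that
\begin{equation}\label{eq:E1}
\|u_{s+1}\|_0\le C\big(\|\cP u\|_s+\mathcal N+\|u\|_s\big).
\end{equation}

Next we solve the expression for $\cP u$ for $\Delta_\gamma u$. Using $f=O(\varepsilon)$, we get
\begin{equation}\label{eq:E2}
\|\Delta_\gamma u\|_{s-1}\le C\big(\|\cP u\|_{s-1}+(\varepsilon+\epsilon)\|u\|_{s+1}+\|u\|_s\big).
\end{equation}
For every $\tau>0$ we also have
\begin{equation}\label{eq:E3}
\mathcal N\le\tau\|u_{s+1}\|_0+C_\tau\big(\|\Delta_\gamma u\|_{s-1}+\|u\|_s\big).
\end{equation}
Indeed, expand $u$ in spherical harmonics. For a coefficient $U$ of degree $\ell$ and for $i\le s$, the interpolation inequality on a half-line gives
\[
\ell^{s+1-i}\|U^{(i)}\|_{L^2}\le\tau\|U^{(s+1)}\|_{L^2}+C_\tau\ell^{s+1}\|U\|_{L^2},
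\]
and \eqref{eq:E3} follows by summation. Now $\|u\|_{s+1}\le C(\|u_{s+1}\|_0+\mathcal N+\|u\|_s)$. We fix $\tau$ small, and then $\varepsilon$ and $\epsilon$. Combining \eqref{eq:E1}--\eqref{eq:E3} yields
\begin{equation}\label{eq:collar}
\|u\|_{s+1}\le C\big(\|\cP u\|_s+\|u\|_s\big).
\end{equation}

\textbf{Step 2: away from the horizon.} The number $\varepsilon$ is now fixed. On $r\ge1+\varepsilon/8$ the operator $P_0$ is uniformly elliptic and asymptotic to the Euclidean Laplacian, and $\delta$ is not an exceptional weight. For $u$ supported in $r\ge1+\varepsilon/4$, the standard estimate \cite[Theorem 1.10]{Bartnik} and interior regularity give
\[
\|u\|_{s+1,\delta}\le C\big(\|P_0u\|_{s-1,\delta-2}+\|u\|_{s,\delta+1}\big).
\]
We have $\|\Pi_L\cR u\|_{s-1,\delta-2}\le C\epsilon\|u\|_{s+1,\delta}$ and $\|\cA u\|_{s-1,\delta-2}\le C\|u\|_{s,\delta+1}$. After decreasing $\epsilon$, the same estimate therefore holds with $\cP$ in place of $P_0$.

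\textbf{Step 3: combining the estimates.} Let $\chi_1(r)$ equal $1$ for $r\le1+\varepsilon/2$ and $0$ for $r\ge1+\varepsilon$. Let $\chi_2(r)$ equal $0$ for $r\le1+\varepsilon/4$ and $1$ for $r\ge1+\varepsilon/3$. The commutators $[\cP,\chi_i]$ have order one and compact support. Step~2 applied to $\chi_2u$ gives
\[
\|\chi_2u\|_{s+1,\delta}\le C\big(\|\cP u\|_{s,\delta-2}+\|u\|_{s,\delta+1}\big).
\]
Since $[\cP,\chi_1]$ is supported where $\chi_2=1$, \eqref{eq:collar} gives the same bound for $\chi_1u$, and hence for $u$. Finally, the compactness of $H^{s+1}_\delta\subset H^s_{\delta+1}$ implies $\|u\|_{s,\delta+1}\le\tau\|u\|_{s+1,\delta}+C_\tau\|u\|_{0,0}$ for every $\tau>0$. This proves \eqref{eq:estimate}.
\end{proof}

By Lemma~\ref{le:mono},
\begin{equation}\label{eq:liouville}
u\in C^2(M),\quad P_0u=0,\quad u\to0\mbox{ at infinity}\qquad\Longrightarrow\qquad u=0 .
\end{equation}

\begin{proposition}\label{pr:solve}
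Let $\delta\in(2-n,0)$ and $s\ge n+2$. There exist $\epsilon,C>0$ such that, for every $\epsilon$-perturbation $\cR$ of regularity $s$ and every $F\in H^s_{\delta-2}$, the equation $(P_0+\cR)u=F$ has a solution with $\|u\|_{s+1,\delta}\le C\|F\|_{s,\delta-2}$.
\end{proposition}
\begin{proof}
We first claim that for small $\epsilon$, uniformly in $L<\infty$,
\begin{equation}\label{eq:inj}
\|u\|_{s+1,\delta}\le C\|(P_0+\Pi_L\cR)u\|_{s,\delta-2}\qquad\mbox{ for }u\in\cX_L .
\end{equation}
Otherwise there are sequences $\epsilon_j\to0$, $\cR_j$, $L_j$, and $u_j$ with $\|u_j\|_{s+1,\delta}=1$ for which the right side tends to zero. A subsequence converges weakly in $H^{s+1}_\delta$ and strongly in $H^0_0$. The limit is nonzero by \eqref{eq:estimate} and solves $P_0u=0$. This contradicts \eqref{eq:liouville}.

Fix $L<\infty$ and give $\cX_L$ the graph norm of $P_0$. We check that $P_0:\cX_L\to\Pi_LH^s_{\delta-2}$ is onto. Its range is closed by \eqref{eq:inj}, so it suffices to treat a smooth, compactly supported source proportional to one spherical harmonic of degree $\ell$. The resulting ODE has a regular singular point at $r=1$ with double exponent $0$. It thus has a solution that is smooth at $r=1$, and its homogeneous version has a nonzero smooth solution $U_1$. By \eqref{eq:liouville}, $U_1$ is independent of the homogeneous solution that decays like $r^{2-n-\ell}$. Subtracting a multiple of $U_1$ therefore produces a solution in $\cX_L$.

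Since $\cR$ contains at most one radial derivative, $\Pi_L\cR$ is bounded from $\cX_L$ to $\Pi_LH^s_{\delta-2}$. We apply the method of continuity to $P_0+\tau\Pi_L\cR$ for $0\le\tau\le1$, using \eqref{eq:inj}. It gives $u_L\in\cX_L$ with $\Pi_L(P_0+\cR)u_L=\Pi_LF$ and $\|u_L\|_{s+1,\delta}\le C\|F\|_{s,\delta-2}$. A weak limit as $L\to\infty$ is the desired solution.
\end{proof}

\subsection{Harmonic coordinates for the Myers--Perry metrics}
For the explicit family we need harmonic coordinates that extend across the horizon and depend smoothly on the parameters.

\begin{lemma}\label{le:MP}
There is $r_1<1$ such that, for $(\mu,\ba)$ near $(1,0)$, the wave equation of $g_{\mu,\ba}$ on $\R\times\{r\ge r_1\}$ has an $\R^{1+n}$-valued solution
\[
Y_{\mu,\ba}=\big(t+\tau_{\mu,\ba}(x),\ y_{\mu,\ba}(x)\big).
\]
The functions $\tau_{\mu,\ba}$ and $y_{\mu,\ba}-x$ depend smoothly on $(\mu,\ba)$ in $C^j_{3-n}$ for every $j$. Moreover, $y_{1,0}=B(r)\theta$ with $B>0$ and $B'>0$.
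\end{lemma}
\begin{proof}
Let $D(\rho)=\rho^{-1}\det(\rho+\ba)$. Differentiating $x=(\rho+\ba)\omega$ and using the skew-symmetry of $\ba$, we find for the Euclidean gradient $\nabla\rho$ that
\begin{gather*}
J=\rho^2D\,|(\rho+\ba)^{-1}\omega|^2,\qquad J\nabla\rho=\rho D\,(\rho-\ba)^{-1}\omega,\\
J|\nabla\rho|^2=D,\qquad J\,d\omega(\nabla\rho)=D\,\ba(\rho^2-\ba^2)^{-1}\omega .
\end{gather*}
The last expression is a rotation field on the sphere, so it is divergence free. Thus the Euclidean Laplacian of a function $\phi(\rho)$ is $J^{-1}(D\phi')'$, where in this proof a prime denotes $d/d\rho$.

The metric \eqref{eq:MP} has determinant $-1$, and $\omega\cdot\nabla=\pa_\rho$ at fixed $\omega$. For stationary $u$ it follows that
\begin{equation}\label{eq:boxMP}
J\Box u=J\Delta u-\mu\,\pa_\rho(\rho\,\pa_\rho u),\qquad J\Box t=\mu,\qquad J\,g_{\mu,\ba}^{-1}(d\rho,d\rho)=D-\mu\rho .
\end{equation}
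Hence $t+\tau(\rho)$ solves the wave equation if
\[
\tau'=-\mu\,\frac{\rho-\rho_+}{D-\mu\rho}.
\]
This function is smooth at $\rho_+$ and is $O(\rho^{2-n})$. We choose $\tau$ to vanish at infinity.

For the spatial coordinates we take $y=E(\rho)x$, where the matrix $E$ commutes with $\ba$. By \eqref{eq:boxMP}, $\Box y=0$ holds if
\begin{equation}\label{eq:E}
(\rho+\ba)(DE')'+2\rho D(\rho-\ba)^{-1}E'=\mu\big(\rho\,((\rho+\ba)E)'\big)' .
\end{equation}
The coefficient of $E''$ is $(D-\mu\rho)(\rho+\ba)$. Near $\rho_+$ the equation has the form $(\rho-\rho_+)E''+b_1E'+b_0E=0$, with analytic coefficients and with $b_1(\rho_+)$ close to the identity. The Frobenius method gives a solution with $E(\rho_+)=I$. It commutes with $\ba$ and is analytic in $(\rho,\mu,\ba)$.

For large $\rho$, \eqref{eq:E} reads
\[
(\rho^{n+1}E')'=O(\rho^{-2})\,\rho^{n+1}E'+O(\rho)\,E .
\]
Integration gives $E=E_\infty+O(\rho^{2-n})$. Differentiating the equation gives the corresponding bounds for all derivatives in $\rho$ and in the parameters.

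When $(\mu,\ba)=(1,0)$, the scalar $B=rE$ solves $(r^{n-1}fB')'=(n-1)r^{n-3}B$ with $B(1)=1$. So $B$ and $B'$ are positive on $[1,\infty)$, and hence also slightly below $r=1$. In particular $B$ does not decay, which forces $E_\infty>0$. Thus $E_\infty$ is invertible for nearby parameters, and we replace $E$ by $EE_\infty^{-1}$.
\end{proof}

We include translations among the parameters. Let $b=(\mu,\ba,\zeta)$ with $\zeta\in\R^n$, and let $b_0=(1,0,0)$. Set $Y_b=Y_{\mu,\ba}+(0,\zeta)$, and write $Y_0=(t+\tau_0,y_0)$ for $Y_{b_0}$. Fix $r_2\in(r_1,1)$ and let $\mathcal O=\{|y|\ge B(r_2)\}$. For $b$ near $b_0$, the map $Y_b$ is a coordinate system whose image contains $\R\times\mathcal O$. Let $G_b(y)$ be the matrix of $g_{\mu,\ba}$ in these coordinates. Then $G_b-\eta$ depends smoothly on $b$ in $C^j_{2-n}(\mathcal O)$ for every $j$. Define the finite-dimensional space
\[
\cK=\big\{\pa_{\dot b}G_b\big|_{b_0}\circ y_0\big\},
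\]
where $\dot b$ ranges over all directions. We identify a matrix-valued function $(h_{\alpha\beta})$ on $M$ with the tensor $h_{\alpha\beta}\,dY_0^\alpha dY_0^\beta$.

\begin{proposition}\label{pr:kernel}
Let $h$ be as in Theorem~\ref{th:linear}. Suppose that $h$ also satisfies the linearized harmonic gauge condition $\frac d{d\lambda}\big|_{\lambda=0}\Box_{g_0+\lambda h}Y_0=0$. Then $h\in\cK$.
\end{proposition}
\begin{proof}
The elements of $\cK$ lie in $C^{10}_{-q}$ and satisfy both linearized equations. The one given by $\dot b=(\dot\mu,\dot\ba,0)$ differs from $\dot g_{\dot\mu,\dot\ba}$ by the Lie derivative of $g_0$ along a stationary field that decays at infinity. Subtracting it and using Theorem~\ref{th:linear}, we may assume that $h=\cL_Xg_0$ with $X=\zeta^i\pa_i+o(1)$.

The gauge condition now says that $P_0\big(X(Y_0^\alpha)\big)=0$. By \eqref{eq:liouville}, $X(Y_0)=(0,\zeta)$. Thus $X$ is a constant translation in the coordinates $Y_0$, and $h$ is the element of $\cK$ given by $\dot b=(0,0,-\zeta)$.
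\end{proof}

\section{Uniqueness}\label{se:unique}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Fix $1<q_2<q_1<q$. Let $g_j$ be stationary vacuum black holes on $\R\times M$ with $g_j\to g_0$ in $C^m_{-q}$, where $m\ge n+3$ is chosen in Step~2. It suffices to prove the conclusion for all large $j$.

\textbf{Step 1: choice of coordinates and parameters.} The functions $\Box_{g_j}Y_0^\alpha$ are stationary and tend to zero in $C^{m-1}_{-1-q}$. We apply Proposition~\ref{pr:solve} to \eqref{eq:Pg} with $s=m-1$ and $\delta=1-q_1$. This gives solutions $Y_j=(t+\tau_j,y_j)$ of $\Box_{g_j}Y_j=0$ with
\[
Y_j-Y_0\to0\quad\mbox{ in }C^{m-n}_{1-q_1}.
\]
For large $j$, the map $y_j$ is a proper embedding of $M$ into $\mathcal O$. Let $G^{(j)}$ be the matrix of $g_j$ in the coordinates $Y_j$, viewed as a function on $M$. Then $G^{(j)}-G_{b_0}\circ y_0\to0$ in $C^{m-n-1}_{-q_1}$.

Restrict $b$ to an affine subspace through $b_0$ on which $\dot b\mapsto\pa_{\dot b}G_b|_{b_0}\circ y_0$ is an isomorphism onto $\cK$. The finite-dimensional implicit function theorem gives $b_j\to b_0$ such that
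\[
h_j:=G^{(j)}-G_{b_j}\circ y_j\quad\mbox{ is orthogonal to }\cK\mbox{ in }H^0_0 .
\]

\textbf{Step 2: the equation for the difference.} In harmonic coordinates, a vacuum metric satisfies
\[
G^{\alpha\beta}\pa_\alpha\pa_\beta G=Q(G,\pa G),
\]
where $Q$ is quadratic in $\pa G$ and smooth in $G$. The operator on the left is the scalar wave operator. Subtracting the equations for $G^{(j)}$ and $G_{b_j}$ in the $y$ variables gives
\[
\Box_{g_j}h_j=Q(G^{(j)},\pa G^{(j)})-Q(G_{b_j},\pa G_{b_j})-\big((G^{(j)})^{-1}-G_{b_j}^{-1}\big)^{\alpha\beta}\pa_\alpha\pa_\beta G_{b_j}.
\]
By the fundamental theorem of calculus, the right side is linear in $(h_j,\pa h_j)$. Returning to the $x$ variables and using \eqref{eq:Pg}, we obtain
\[
(P_0+\cR_j+\cA_j)h_j=0 .
\]
The coefficients of $\cR_j$ tend to zero in $C^{m-1}_0$. The first and zeroth order coefficients of $\cA_j$ converge in $C^{m-n-2}_{-2}$ and $C^{m-n-2}_{-3}$, respectively, and their limits depend only on $g_0$.

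In particular, the constant $K$ in Proposition~\ref{pr:estimate} can be chosen to depend only on $n$. We fix an integer $s\ge\max\{K+2,n+10\}$ and then set $m=s+n+3$. With this choice $h_j\in C^{s+2}_{-q_1}\subset H^{s+2}_{-q_2}$. For large $j$, Proposition~\ref{pr:estimate} with $L=\infty$ gives
\begin{equation}\label{eq:compact}
\|h_j\|_{s+1,-q_2}\le C\|h_j\|_{0,0}.
\end{equation}

\textbf{Step 3: the difference vanishes.} Suppose that $h_j\ne0$ along a subsequence. By \eqref{eq:compact}, a further subsequence of $h_j/\|h_j\|_{0,0}$ converges weakly in $H^{s+1}_{-q_2}$, and strongly in $H^0_0$ and $C^2_{\mathrm{loc}}$. The limit $h$ lies in $C^{10}_{-q_2}$, has norm one in $H^0_0$, and is orthogonal to $\cK$.

Both $G^{(j)}$ and $G_{b_j}$ satisfy the vacuum equations and the harmonic gauge condition. We subtract these equations, divide by $\|h_j\|_{0,0}$, and let $j\to\infty$. It follows that $h$ satisfies their linearizations at $g_0$. Proposition~\ref{pr:kernel} gives $h\in\cK$, which is a contradiction. Thus $h_j=0$ for all large $j$.

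\textbf{Step 4: identification of the horizon.} Write $b_j=(\mu,\ba,\zeta)$ and $\Phi=Y_{b_j}^{-1}\circ Y_j$. We have shown that $\Phi^*g_{\mu,\ba}=g_j$. The map $\Phi$ is a proper embedding and commutes with time translations. It is smooth, being a $C^2$ isometry between smooth metrics.

The image of the boundary is a null hypersurface $\R\times S$, where $S$ is a sphere close to $\{r=1\}$. At a maximum or a minimum of $\rho$ on $S$, the form $d\rho$ is conormal to this hypersurface and is therefore null. By \eqref{eq:boxMP}, $D=\mu\rho$ at these points, and so $\rho=\rho_+$. Hence $S=\{\rho=\rho_+\}$, and the image of $\Phi$ is the Myers--Perry exterior.
\end{proof}

For Theorem~\ref{th:slow} we use the static uniqueness theorem \cite{Hwang,GIS} in the following form. Let $(\Sigma,\g)$ be connected and complete, with nonempty compact boundary and one asymptotically flat end of order $q>\frac{n-2}2$. Suppose that $(\g,N)$ is static vacuum, with $N>0$ in the interior, $N=0$ and $dN\neq0$ on $\pa\Sigma$, and $N\to1$ at infinity. Then $(\Sigma,\g,N)$ is a Schwarzschild exterior of positive mass. This theorem depends on the positive mass theorem, for which we refer to \cite{SY} when $n\ge8$. The staticity argument below is the classical one for black holes without ergoregion; cf.\ \cite{Hajicek}.

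\begin{proof}[Proof of Theorem~\ref{th:slow}]
Suppose that $g_j$ are counterexamples with $\epsilon_j\to0$. Fix $q'$ with $1<q'<\min\{q,2\}$. A subsequence converges in every $C^m_{-q'}$ to a stationary vacuum black hole $g$ satisfying the same bounds. We will find coordinates in which $g=g_0$.

Let $F=-g(T,T)$, so that $F\ge z/\Lambda_0$. Since $T$ is tangent to the null boundary, $F\le0$ there. Hence $F=0$ and $dF\ne0$ on $\pa\Sigma$, and the boundary is a nondegenerate Killing horizon of $T$. Write $g(T,\cdot)=-F\,dt+\beta$. Then $dF=2\kappa\beta$ at boundary points. The surface gravity $\kappa\neq0$ is constant on each component, by the zeroth law in vacuum.

In the interior, $g=-F(dt-\vartheta)^2+\g$ with $\vartheta=\beta/F$. Near each boundary component,
\begin{equation}\label{eq:theta}
\vartheta-\frac{dF}{2\kappa F}\quad\mbox{ is smooth up to }\pa\Sigma .
\end{equation}
So $d\vartheta=d\vartheta_1$ for a form $\vartheta_1$ that is smooth on $\Sigma$ and equals $\vartheta$ outside a compact set. The inverse of $\g$ is the spatial block $g^{ij}$ of $g^{-1}$, and \eqref{eq:twist} reads
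\[
\pa_i\Big(F\sqrt{|\det g|}\,g^{ik}g^{jl}(d\vartheta_1)_{kl}\Big)=0 .
\]
Multiply by $\vartheta_1$ and integrate over $\Sigma$. The boundary term at $\pa\Sigma$ vanishes because of the factor $F$. The one at infinity vanishes because $2q>n-2$. Thus $d\vartheta=0$, and $(\g,N)$ is static vacuum for $N=\sqrt F$.

The metric $\g=g_{ij}dx^idx^j+\beta^2/F$ is smooth and nondegenerate up to $\pa\Sigma$ when $N$ is used as the boundary defining function. This follows from \eqref{eq:theta}, which also shows that $|dN|_\g=|\kappa|$ there. The static uniqueness theorem therefore applies. After rescaling, there are coordinates $(r,\theta)$ in the interior such that $\g=\g_0$ and $F=f(r)$.

These coordinates are smooth up to the boundary in the original smooth structure. Indeed, $r$ is a smooth function of $F$. The map $\theta$ is constant along the field $V=F^{-1}g^{ij}\pa_jF\,\pa_i$. This field is smooth up to $\pa\Sigma$, because the spacetime gradient of $F$ is parallel to $T$ there. It is transverse to $\pa\Sigma$, because $V(F)=(f')^2$.

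Replacing $t$ by $-t$ if necessary, we have $\kappa=f'(1)/2$. By \eqref{eq:theta}, the closed form $dr/f-dr-\vartheta$ is smooth on $\Sigma\cong M$, and so it equals $d\phi$ for a smooth function $\phi$. In the coordinates $(t+\phi,\,r\theta)$ we have $g=g_0$.

The old and new spatial charts are both asymptotically flat for $\g$. Their radial functions are thus comparable, and the Jacobian of the transition map and its inverse are bounded. The transformation law for Christoffel symbols shows that the Jacobian lies in $C^j_0$ for all $j$, and the same is true of $d\phi$. Hence the two coordinate systems define equivalent $C^m_{-q'}$ norms. It follows that $g_j\to g_0$ in $C^m_{-q'}$ in the new coordinates. By Theorem~\ref{th:local}, $g_j$ is a Myers--Perry exterior for large $j$, which is a contradiction.
\end{proof}

\end{document}
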